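\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\aGm}{\mathsf{G}_\mathrm{m}}
\newcommand{\aAut}{\mathsf{Aut}}
\newcommand{\aA}{\mathsf{A}}
\newcommand{\aB}{\mathsf{B}}
\newcommand{\aG}{\mathsf{G}}
\newcommand{\aH}{\mathsf{H}}
\newcommand{\aM}{\mathsf{M}}
\newcommand{\aN}{\mathsf{N}}
\newcommand{\aS}{\mathsf{S}}
\newcommand{\aT}{\mathsf{T}}
\newcommand{\aU}{\mathsf{U}}
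\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fo}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Pro-isomorphic zeta functions of nilpotent groups]{Pro-isomorphic zeta functions of nilpotent groups: formulae, functional equations and degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berman, Klopsch and Onn computed the local pro-isomorphic zeta functions of a family of class-$2$ nilpotent groups $\Delta_{m,n}$, and deduced functional equations and a meromorphic continuation. We give a geometric formula for almost all local factors of an arbitrary finitely generated, torsion-free nilpotent group, together with a reciprocity law. It follows that \emph{every} such group of class $2$ has local functional equations, with an explicit symmetry factor. This fails in class~$3$. In any class, the global zeta function continues meromorphically past its abscissa of convergence.

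We also determine the degree of almost all local factors. This settles a conjecture of the same authors: its prediction for symmetry factors is correct, while its prediction for degrees is false and becomes correct when gradings are taken over~$\Q_p$. Finally, we extend the formula for $\Delta_{m,n}$, at all primes, from projective spaces to minuscule flag varieties, and we construct a class-$2$ group whose pro-isomorphic zeta function is not finitely uniform.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Gamma$ is a finitely generated, torsion-free nilpotent group of Hirsch length~$h$. A subgroup of finite index is \emph{pro-isomorphic} if it has the same profinite completion as~$\Gamma$, up to isomorphism. Let $a_n^\wedge(\Gamma)$ be the number of these subgroups of index~$n$. Grunewald, Segal and Smith~\cite{GSS} introduced the series
\[
\zeta^\wedge_\Gamma(s)=\sum_{n\ge1}a_n^\wedge(\Gamma)n^{-s}=\prod_p\zeta^\wedge_{\Gamma,p}(s)
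\]
and proved that each Euler factor is a rational function of~$p^{-s}$.

They also linearised the problem. Let $L$ be a $\Z$-Lie lattice spanning the rational Lie algebra of~$\Gamma$. Put $L_p=\Z_p\otimes L$, and $L_K=K\otimes L$ for a field~$K$. For almost all~$p$, the factor $\zeta^\wedge_{\Gamma,p}(s)$ counts the Lie sublattices of $L_p$ isomorphic to~$L_p$. It is therefore the integral of $|\det|_p^s$ over the integral matrices in the group of $\Q_p$-points of the algebraic automorphism group $\aAut(L)\subseteq\GL_h$.

Such integrals were evaluated by Igusa~\cite{Ig}, du Sautoy and Lubotzky~\cite{dSL} and Berman~\cite{Be}, and recently for quasi-split reductive groups by du Sautoy~\cite{dS26}. These authors obtain functional equations under hypotheses on the group and its representation. In practice the hypotheses can only be checked once $\aAut(L)$ is known. Berman, Klopsch and Onn~\cite[Theorem~1.4]{BKO} carried out the computation for a two-parameter family of class-$2$ groups~$\Delta_{m,n}$. They expressed the local factors as sums over a symmetric group, and derived functional equations and a meromorphic continuation. Further class-$2$ groups were treated in \cite{BGS,BKO2,MS}, and in each case there are functional equations. Whether this holds throughout class~$2$ has remained open; see \cite[Remark~1.3]{MS}. In class~$4$ there is a counterexample, due to Berman and Klopsch~\cite{BK}.

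\subsection{Main results}\label{sec:results}

Let $K$ be a field of characteristic~$0$. A \emph{grading} of $L_K$ is a decomposition $L_K=\bigoplus_{i\ge0}L_{(i)}$ with $[L_{(i)},L_{(j)}]\subseteq L_{(i+j)}$, and its \emph{weight} is $\sum_i i\dim L_{(i)}$. The grading is \emph{positive} if $L_{(0)}=0$, and \emph{natural} if $L_{(1)}$ generates~$L_K$. Every Lie algebra of class $2$ has a natural grading.

In Section~\ref{sec:aut} we attach to $L$ a connected $\Q$-subgroup $\aG$ of $\aAut(L)$. If $L_\Q$ has a positive grading, then $\aG$ is simply the identity component. Let $\nu$ be the dimension of a maximal unipotent subgroup of $\aG$ over~$\overline\Q$, and let $\rho_p$ be the dimension of a maximal $\Q_p$-split torus of~$\aG$. As usual, $p\to p^{-1}$ denotes inversion of $p$ and of the relevant Frobenius eigenvalues; see Definition~\ref{def:inv}.

\begin{theorem}\label{thm:feq}
Suppose that $\Gamma$ has class $2$. Let $d$ and $n$ be the Hirsch lengths of $\Gamma/[\Gamma,\Gamma]$ and $[\Gamma,\Gamma]$. Then, for almost all primes~$p$,
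\[
\zeta^\wedge_{\Gamma,p}(s)|_{p\to p^{-1}}=(-1)^{\rho_p}\,p^{\,\nu+dn-(d+2n)s}\,\zeta^\wedge_{\Gamma,p}(s).
\]
More generally, suppose that $\Gamma$ has arbitrary class and that $L_\Q$ has a natural grading, of weight~$b$. Then such an equation holds with symmetry factor $(-1)^{\rho_p}p^{a-bs}$, where $a=\nu+\sum_j j\dim\Der_j$ and $\Der_j$ is the space of derivations of $L_\Q$ of degree~$j$.
\end{theorem}

\begin{remark}
For $\Delta_{m,n}$ one has $\rho_p=n+1$ and $\nu=\binom n2+\binom{2m+n-2}{2m-1}+dn$, which gives the factor in \cite[Corollary~1.5]{BKO}. For the $D^*$-groups $\Gamma_{t^m}$ of even Hirsch length, with $m\ge2$, the description of $\aAut(L)$ in \cite[Theorem~1.10]{BKO2} gives the factor $-p^{11m-1-(2m+4)s}$. This agrees with the cases $m=2,3$ computed in~\cite{BKO2}. The exclusion of finitely many primes is unavoidable, as the ramified primes in \cite[Corollary~1.2]{MS} show.
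\end{remark}

Theorem~\ref{thm:feq} is a consequence of our main result, which places no restriction on~$\Gamma$.

\begin{theorem}\label{thm:main}
There are a smooth $\Q$-variety $Y$, containing $\aG$ as the complement of a simple normal crossings divisor with irreducible components $D_i$, $i\in J$, and integers $A_i\in\Z$, $B_i\in\N$, such that for almost all primes~$p$,
\begin{equation}\label{eq:main}
\zeta^\wedge_{\Gamma,p}(s)=\frac1{|\aG(\F_p)|}\sum_{I\subseteq J}|D_I(\F_p)|\prod_{i\in I}\frac{pX_i-1}{1-X_i}.
\end{equation}
Here $X_i=p^{A_i-B_is}$, $D_I=\bigcap_{i\in I}D_i$ and $D_\varnothing=Y$. If $L_\Q$ has a positive grading, then for almost all~$p$,
\begin{equation}\label{eq:rec}
\zeta^\wedge_{\Gamma,p}(s)|_{p\to p^{-1}}=(-1)^{\rho_p}p^{\nu}\sum_{\Lambda\subseteq pL_p,\ \Lambda\cong L_p}|L_p:\Lambda|^{-s}.
\end{equation}
\end{theorem}

Proposition~\ref{pro:rec} gives the version of \eqref{eq:rec} that holds without a positive grading. The next corollary extends the qualitative part of \cite[Corollary~1.6]{BKO} to all nilpotent groups and answers a question in \cite[\S1.5]{BGS}.

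\begin{corollary}\label{cor:mero}
Suppose that $\zeta^\wedge_\Gamma(s)\neq1$. Then its abscissa of convergence is $\alpha=\max_{i\in J}(A_i+1)/B_i$, and it continues meromorphically to $\mathrm{Re}(s)>\alpha-\eta$ for some $\eta>0$. If the maximum is attained by exactly $\beta$ indices, then there is $C>0$ with
\[
\sum_{n\le N}a^\wedge_n(\Gamma)\sim C N^\alpha(\log N)^{\beta-1}.
\]
\end{corollary}

Call a grading of $L_K$ \emph{tight} if $\dim L_{(0)}$ is as small as possible, and let $\wt(L_K)$ be the least weight of a tight grading. When positive gradings exist, tight means positive. The \emph{degree} of a local factor is the degree in $p^{-s}$ of its numerator minus that of its denominator.

For positively graded $L$, Berman, Klopsch and Onn \cite[Conjecture~1.8]{BKO2} predict that for almost all $p$ the degree is, up to sign, the least weight of a positive grading. They predict in particular that this weight is the exponent of $p^{-s}$ in the symmetry factor when there are functional equations. Since $L_\Q$ determines almost all local factors, we read the conjectured value as $\wt(L_\Q)$.

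\begin{theorem}\label{thm:deg}
For every $\Gamma$ and almost all primes $p$, the degree of $\zeta^\wedge_{\Gamma,p}(s)$ is $-\wt(L_{\Q_p})$. If almost all local factors satisfy functional equations, with symmetry factors $\pm p^{a(p)-b(p)s}$ for integers $a(p),b(p)$, then $b(p)=\wt(L_\Q)$ for almost all~$p$.
\end{theorem}

Thus the second prediction holds. The first fails in class~$3$, and so does the existence of functional equations.

\begin{corollary}\label{cor:class3}
\begin{enumerate}
\item There is a group of class $3$ and Hirsch length $6$ whose local factor at $p$ satisfies no functional equation, for almost all~$p$.
\item There is a group of class $3$ and Hirsch length $10$, with $L$ positively graded, such that for almost all $p$ the local factor has degree $-17$ if $p\equiv1\pmod 4$, and degree $-22$ if $p\equiv3\pmod 4$.
\end{enumerate}
\end{corollary}

The data in \eqref{eq:main} come from a resolution of singularities, so the formula is not a closed one in general. We give explicit formulae for two families. The first contains the groups $\Delta_{m,n}$.

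Let $\Phi$ be an irreducible, simply laced root system with simple roots $\alpha_1,\dots,\alpha_l$, Weyl group $W$ and length function~$\ell$. Write the sum of the positive roots as $\sum k_i\alpha_i$, and put $\Des(w)=\{i\mid\alpha_i\in w(\Phi^-)\}$. Let $\Omega$ be the $W$-orbit of a minuscule fundamental weight, ordered by dominance, and put $n=|\Omega|$. For $\tau\in\Omega$ let $\hgt_i(\tau)$ be the coefficient of $\alpha_i$ in $\tau-\min\Omega$. Let $R=\bigoplus R_j$ be the homogeneous coordinate ring over $\Z$ of the corresponding flag variety, so that $R_1$ has weights~$\Omega$. The rank $r_j$ of $R_j$ is the number of chains $\tau_1\ge\dots\ge\tau_j$ in~$\Omega$. We define a Lie lattice
\[
L_{m,\Omega}=R_{m-1}\oplus R_m^\vee\oplus R_1^\vee
\]
by letting $[x,y]\in R_1^\vee$ be the functional $v\mapsto y(xv)$, for $x\in R_{m-1}$ and $y\in R_m^\vee$; the other brackets between summands vanish. Let $\Delta_{m,\Omega}$ be the class-$2$ group with the same commutator relations.

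\begin{theorem}\label{thm:flag}
Let $m\ge2$, or let $m\geq 1$ if the flag variety is a projective space. Then, for every prime~$p$,
\[
\zeta^\wedge_{\Delta_{m,\Omega},p}(s)=\frac{\sum_{w\in W}p^{-\ell(w)}\prod_{i\in\Des(w)}X_i}{(1-X_0)(1-X_\infty)\prod_{i=1}^l(1-X_i)},\qquad X_i=p^{A_i-B_is},
\]
where
\[
A_0=n(r_{m-1}+r_m),\quad B_0=r_{m-1}+n,\quad A_\infty=A_0+r_{2m-1},\quad B_\infty=r_m+n,
\]
and, for $1\le i\le l$, with $d_i=\hgt_i(\max\Omega)$ and $t_i=(m-1)d_i+\frac1n\sum_{\tau\in\Omega}\hgt_i(\tau)$,
\begin{align*}
A_i&=k_i+A_0t_i+\sum_{\tau_1\ge\dots\ge\tau_{2m-1}}\ \sum_{j=m}^{2m-1}\hgt_i(\tau_j),\\
B_i&=\big(mr_m-(m-1)r_{m-1}+n\big)t_i-m(m-1)(r_m-r_{m-1})d_i.
\end{align*}
\end{theorem}

For $\mathbb P^{n-1}$ the ring $R$ is a polynomial ring and $\Delta_{m,\Omega}=\Delta_{m,n}$. Here $k_i=i(n-i)$, $d_i=1$ and $nt_i=(m-1)n+i$, and the sum over chains is the quantity $C_i(m,n)$ evaluated in \cite[\S4]{BKO}. So this case is \cite[Theorem~1.4]{BKO}. The other cases are Grassmannians, even-dimensional quadrics, spinor varieties and two varieties of types $E_6$ and~$E_7$.

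The second family shows that the point counts in \eqref{eq:main} cannot be replaced by combinatorial data. Recall that $\zeta^\wedge_\Gamma(s)$ is \emph{finitely uniform} if each local factor equals $F(p,p^{-s})$ for one of finitely many rational functions~$F$. For subgroup and normal subgroup zeta functions this can fail, by du Sautoy~\cite{dS01}. The pro-isomorphic case is recorded as open in \cite[\S1.1]{BGS}.

\begin{theorem}\label{thm:quad}
Let $Q_1,\dots,Q_r$ be integral quadratic forms in $l\ge1$ variables, and let $N_k(p)$ be the number of their common zeros in $(\Z/p^k\Z)^l$. Put $n=3l+r+1$ and $d=2(l+r+n+2)$. There is a group $\Gamma_Q$ of class $2$ and Hirsch length $d+n$ such that, for almost all~$p$,
\[
\zeta^\wedge_{\Gamma_Q,p}(s)=\sum_{k\ge0}N_k(p)\Big(\frac{p^{2k+1}-1}{p-1}\Big)^{n+1}p^{k(3r+2dn-(d+2n)s)}.
\]
In particular, there is a group of class $2$ and Hirsch length $61$ whose pro-isomorphic zeta function is not finitely uniform.
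\end{theorem}

\subsection{Methods}

The approach of \cite{dSL,Be,BKO} is to integrate first over the unipotent radical. This leaves a weight function on a reductive group, which is hard to control when the lifting condition of \cite{dSL} fails. We do not split the group. We resolve the singularities of its closure in $\Mat_h$ and obtain \eqref{eq:main} by the method of Denef~\cite{De}, as is done for height integrals in~\cite{CLT}. Corollary~\ref{cor:mero} then follows as in the work of du Sautoy and Grunewald~\cite{dSG}.

The idea of deriving functional equations from Poincar\'e duality is due to Denef and Meuser~\cite{DM}, and Voll~\cite{Vo} developed it for other zeta functions of groups. Our varieties $D_I$ are not projective, but a grading contracts each of them onto a projective subvariety. The duality between the two is of the kind studied by Hausel and Rodriguez-Villegas~\cite{HRV}, and it yields~\eqref{eq:rec}. For a split torus, the resulting identity is Stanley's reciprocity for cones~\cite{St}. The factor $(-1)^{\rho_p}p^\nu$ appears for reductive groups in~\cite{dS26}.

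To find the degree we must show that a certain leading coefficient is not zero. We compute it modulo a large divisor of $p-1$, in the spirit of Evseev's reduced zeta functions~\cite{Ev}.

\section{The Lie lattices and their algebraic automorphism groups}\label{sec:aut}

Matrices act on row vectors from the right. We identify a grading of $L_K$ with the cocharacter $\xi$ of $\aAut(L)$ for which $\xi(t)$ acts on $L_{(i)}$ as~$t^i$. Then $\xi(0)$ is the projection onto~$L_{(0)}$.

\subsection{The group $\aG$}
The dimension $h_0$ of $L_{(0)}$ in a tight grading does not depend on~$K$; compare Cornulier~\cite{Co}. Indeed, over $\overline K$ any grading can be conjugated into a fixed maximal torus defined over~$\Q$. The product of its Galois conjugates is then a grading of $L_\Q$ whose component of degree $0$ is no larger.

\begin{definition}
Fix a tight grading $\delta$ of $L_\Q$ and put $\eps=\delta(0)$. Let $\aG$ be the identity component of $\{g\in\aAut(L)\mid g\eps=\eps\}$, and let $\aM$ be the Zariski closure of $\aG$ in $\Mat_h$.
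\end{definition}

The image of $\delta$ lies in~$\aG$. If $\delta$ is positive, then $\eps=0$ and $\aG=\aAut(L)^\circ$.

\begin{lemma}\label{lem:orbit}
For every prime $p$, the Lie sublattices of $L_p$ isomorphic to $L_p$ lie in finitely many $\aG(\Q_p)$-orbits of lattices. For almost all $p$ they all lie in the orbit of~$L_p$, and the same holds over the unramified extensions of~$\Z_p$.
\end{lemma}

\begin{proof}
Put $\aA=\aAut(L)^\circ$. We first show, over $\overline\Q$, that the orbit $\aA\eps$ is closed in $\Mat_h$. The closure $\overline\aA$ is a monoid containing~$\eps$. Each $x\in\overline\aA$ is the value at $t=0$ of some $g\in\aA(\overline\Q((t)))$ with entries in $\overline\Q[[t]]$. Group the generalised eigenspaces of $g$ by the valuations of the eigenvalues. After rescaling the valuations, this gives a grading. Hence at least $h_0$ eigenvalues are units, and $x$ has rank at least~$h_0$.

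It follows that $\eps\overline\aA\eps$ is a closed submonoid of $\GL(L_{(0)})$, and thus a group. If $x\in\overline{\aA\eps}$, then $\eps x=\eps x\eps$ lies in this group, so $\eps\in\overline\aA x\subseteq\overline{\aA x}$. The orbits $\aA x$ and $\aA\eps$ have the same closure and therefore coincide. So $\aA\eps$ is closed.

Consequently the morphism $\aAut(L)/\aG\to\Mat_h$, $g\aG\mapsto g\eps$, is finite. The sublattices in question are the $L_pg$ with $g\in\Aut(L_{\Q_p})\cap\Mat_h(\Z_p)$. The corresponding points $g\aG$ lie in a compact subset of $(\aAut(L)/\aG)(\Q_p)$. The orbits of $\Aut(L_p)$ are open, so only finitely many meet this subset. This proves the first claim.

For almost all $p$ the morphism is finite over~$\Z_p$, so $g\aG$ is a $\Z_p$-point of the quotient. Moreover, its fibre in $\aAut(L)$ is a torsor under the smooth connected group~$\aG$. By Lang's theorem and Hensel's lemma, the fibre contains some $k\in\Aut(L_p)$. Then $L_pg=L_pk^{-1}g$ with $k^{-1}g\in\aG(\Q_p)$. The same argument applies to unramified extensions.
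\end{proof}

Let $c(L_K)$ be the number of tight gradings of weight $\wt(L_K)$ among the cocharacters of a maximal $K$-split torus of $\aAut(L)$. All such tori are conjugate under $\Aut(L_K)$, so this is well defined. Since $\wt(L_K)\le\wt(L_\Q)$, we have
\begin{equation}\label{eq:cbound}
1\le c(L_K)\le(\wt(L_\Q)+1)^h.
\end{equation}

\begin{lemma}\label{lem:tight}
Let $\aS$ be a maximal $K$-split torus of $\aG$ containing the image of~$\delta$. Among the gradings $\xi\colon\aGm\to\aS$ with $\xi(0)=\eps$, the least weight is $\wt(L_K)$, and it occurs $c(L_K)$ times.
\end{lemma}

\begin{proof}
Extend $\aS$ to a maximal $K$-split torus $\aS'$ of $\aAut(L)$, and let $\xi$ be a grading in~$\aS'$. The degree-$0$ component of $\xi\delta$ is the intersection of those of $\xi$ and~$\delta$. So $\xi$ is tight if and only if $\xi(0)=\eps$. In that case its image lies in $(\aS'\cap\aG)^\circ=\aS$.
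\end{proof}

\subsection{The lattices $L_{m,\Omega}$}
We use the following facts from standard monomial theory~\cite{Se}. The ring $R$ is generated by a weight basis $x_\tau$, $\tau\in\Omega$, of~$R_1$. The \emph{standard monomials} $x_{\tau_1}\cdots x_{\tau_j}$ with $\tau_1\ge\dots\ge\tau_j$ form a $\Z$-basis of~$R_j$. The ideal $\mathcal I$ of relations is generated by quadratic straightening relations. These express $x_\sigma x_\tau$, for incomparable $\sigma,\tau$, as an integral combination of products $x_{\sigma'}x_{\tau'}$ with $\sigma'>\sigma$, $\sigma'>\tau$ and $\sigma'+\tau'=\sigma+\tau$.

\begin{lemma}\label{lem:autflag}
Let $L=L_{m,\Omega}$ be as in Theorem~\ref{thm:flag}, and extend scalars to~$K$. Every automorphism of $L_K$ is a product of one automorphism of each of the following kinds, and all the maps listed are automorphisms.
\begin{enumerate}
\item For a graded automorphism $\beta$ of $R$ and $\mu\in K^\times$: the map given by $\mu\beta$ on $R_{m-1}$, by the contragredient of $\mu\beta$ on $R_m^\vee$, and by the contragredient of $\beta$ on~$R_1^\vee$.
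\item For $\psi\in R_{2m-1}^\vee$: the map sending $x\in R_{m-1}$ to $x+\psi(x\,\cdot)$ and fixing $R_m^\vee\oplus R_1^\vee$.
\item The maps $1+\chi$ with $\chi\in\Hom(L_K/R_1^\vee,R_1^\vee)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps listed clearly respect the bracket. For the converse we argue with points over~$\overline K$. Let $\mathcal X$ be the flag variety. As $R$ is a domain, the evaluation functionals at the points of the cone over $\mathcal X$ form an irreducible set spanning~$R_m^\vee$.

The derived algebra is $R_1^\vee$. For $0\ne v\in R_1$, the alternating form $[\cdot,\cdot](v)$ on $L_K/R_1^\vee$ has radical $(vR_{m-1})^\perp\subseteq R_m^\vee$. Every evaluation functional lies in one of these radicals, so they span~$R_m^\vee$. Hence an automorphism preserves $R_m^\vee\oplus R_1^\vee$. It therefore induces invertible linear maps $\alpha,\beta,\gamma$ of $R_{m-1},R_1,R_m$ with $(xv)\gamma=(x\alpha)(v\beta)$.

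Since $\mathcal I_m$ defines $\mathcal X$, a hyperplane $P\subseteq R_1$ represents a point of $\mathcal X$ exactly when $PR_{m-1}\ne R_m$. In that case $PR_{m-1}$ is the kernel of evaluation at the point. Thus $\beta$ preserves $\mathcal X$ and extends to~$R$. Using (1) we may assume that $\beta=1$. Then every non-zero evaluation functional is an eigenvector of the transpose of~$\gamma$. By irreducibility they lie in a single eigenspace, so $\gamma$ is a scalar, and $\alpha$ is the same scalar. Using (1) again we may assume that this scalar is~$1$.

Up to maps of kind (3), what remains is $x\mapsto x+C_x$, where $C_x\in R_m^\vee$ and $C_x(x'v)=C_{x'}(xv)$. Pull $C$ back to the polynomial ring $S$ on~$R_1$. By \cite[Lemma~2.5]{BKO}, the solutions there are $C_x(y)=\psi(xy)$ with $\psi\in S_{2m-1}^\vee$. In our case $\psi$ vanishes on $S_{m-1}\mathcal I_m=\mathcal I_{2m-1}$, so the map is of kind~(2).
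\end{proof}

\subsection{The lattices $L_Q$}
Let $Q=(Q_1,\dots,Q_r)$, $n$ and $d$ be as in Theorem~\ref{thm:quad}. Consider the graded commutative ring $\cA=\cA_0\oplus\cA_1\oplus\cA_2=\Z\oplus\Z^l\oplus\Z^r$ in which $uv=Q(u+v)-Q(u)-Q(v)$ for $u,v\in\cA_1$. For $a,a'\in\cA$ put $\{a,a'\}=a_0a_1'-a_0'a_1\in\cA_1$, where subscripts denote homogeneous components.

The lattice $Z=\cA\oplus\cA_1\oplus\cA_1$ has rank~$n$. We call the $\cA_0$-coordinate of an element of $Z$ its constant term. Choose a basis $z_1,\dots,z_n$ of $Z$ in which every constant term is~$1$, and put $z_0=z_1+\dots+z_n$. Let
\[
V=\cA^{\oplus2}\oplus P_0\oplus\dots\oplus P_n,\qquad P_i=\Z^2,
\]
which has rank~$d$. Define $L_Q=V\oplus Z$, with $Z$ central, with distinct summands of $V$ commuting, and with
\[
[(a,b),(a',b')]=\big(ab'-a'b,\{a,a'\},\{b,b'\}\big)\ \text{ on }\cA^{\oplus2},\qquad [v,v']=\det(v,v')z_i\ \text{ on }P_i.
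\]
Then $Z=[L_Q,L_Q]$. Let $\Gamma_Q$ be the corresponding group.

\begin{lemma}\label{lem:autquad}
The identity component of $\aAut(L_Q)$ acts on $Z$ by scalars. Over~$K$, a linear map of $V=L_Q/Z$ is induced by an automorphism that is scalar on $Z$ if and only if, for some $\lambda\in K^\times$, it acts on each $P_i$ with determinant $\lambda^2$ and on $\cA^{\oplus2}$ by a matrix
\begin{equation}\label{eq:matrix}
\lambda\begin{pmatrix}c&b\\ b'&c^{-1}\end{pmatrix},\qquad c\in1+\cA_1+\cA_2,\quad b,b'\in\cA_2.
\end{equation}
The scalar on $Z$ is then $\lambda^2$.
\end{lemma}

\begin{proof}
Consider, over $\overline K$, the set of lines of the form $[v,V]$ with $v\in V$. Suppose that $v$ gives such a line and has a non-zero component in~$\cA^{\oplus2}$. Then the line projects onto a one-dimensional ideal of~$\cA$, so its elements have constant term~$0$. Any other $v$ giving a line lies in a single $P_i$, and the line is $\langle z_i\rangle$. Thus the $\langle z_i\rangle$ are isolated points of an invariant subset of $\mathbb P(Z)$, and the identity component fixes each of them. As they form a projective frame, it acts on $Z$ by scalars.

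Let $g$ be the map on $V$ induced by an automorphism acting on $Z$ as~$\mu$. It preserves $P_i=\{v\mid[v,V]\subseteq\langle z_i\rangle\}$, with determinant~$\mu$. It also preserves the common centraliser $\cA^{\oplus2}$ of the~$P_i$. There $\det(vg,v'g)=\mu\det(v,v')$. This $\cA$-bilinear form is non-degenerate, so $g$ is $\cA$-linear. Hence $g$ is a matrix $(g_{ij})$ over $\cA$ with determinant~$\mu$.

The other two components of the bracket have radicals $\cA_2\oplus\cA$ and $\cA\oplus\cA_2$. Thus $g_{12},g_{21}\in\cA_2$, and so $g_{11}g_{22}=\mu$. Finally, $\{ac,a'c\}=c_0^2\{a,a'\}$ for all $c\in\cA$. So these two components are multiplied by $\mu$ precisely when the constant terms of $g_{11}$ and $g_{22}$ have square~$\mu$. This gives \eqref{eq:matrix}, and also the converse.
\end{proof}

\subsection{Two lattices of class $3$}
Let $L'$ have basis $x_1,\dots,x_4,y_1,y_2$ and non-zero brackets
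\[
[x_1,x_2]=x_3,\qquad[x_1,x_3]=[y_1,y_2]=x_4.
\]
Identify $\Z y_1+\Z y_2$ with a copy $y(\Z[i])$ of the Gaussian integers. Let $L''$ be the lattice of rank $10$ obtained from $L'$ by adjoining two further copies $u(\Z[i])$ and $v(\Z[i])$, the only new brackets being $[y(a),u(b)]=v(ab)$. Both lattices have positive gradings.

\begin{lemma}\label{lem:small}
We have $c(L'_K)=2$ for every~$K$. Moreover, $\wt(L''_K)=17$ if $-1$ is a square in~$K$, and $\wt(L''_K)=22$ otherwise.
\end{lemma}

\begin{proof}
The diagonal automorphisms of $L'_K$ form a split torus. Its six weights are distinct, so it is a maximal torus. A grading in it gives $x_1,x_2,y_1,y_2$ degrees $a,b,c_1,c_2$ with $c_1+c_2=2a+b$, and has weight $6a+4b$. The positive gradings of least weight have $a=b=1$ and $\{c_1,c_2\}=\{1,2\}$. There are two of them.

Suppose that $-1$ is a square in~$K$, and use the two primitive idempotents of $K\otimes\Z[i]$ as a basis for each of the three copies in~$L''_K$. The diagonal torus again has distinct weights and is maximal. Let $e_1,e_2$ be the degrees of the basis vectors of the copy~$u$. The only constraint is $c_1+c_2=2a+b$, and the weight is
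\begin{equation}\label{eq:wt}
8a+5b+2(e_1+e_2).
\end{equation}
Its least value on positive gradings is $17$.

Now suppose that $K(i)$ is a quadratic extension. The cocharacters with $c_1=c_2$ and $e_1=e_2$ define a $K$-split torus. Its weight spaces are the lines $Kx_j$ and the three copies of~$K(i)$. A cocharacter commuting with this torus gives a diagonalisable derivation that preserves these spaces. Its restrictions $\alpha,\beta,\gamma$ to the three copies satisfy $\gamma(ab)=\alpha(a)b+a\beta(b)$. Hence $a\mapsto\alpha(a)-\alpha(1)a$ is a $K$-derivation of $K(i)$, and so is zero. It follows that $\alpha,\beta,\gamma$ are multiplications by elements of~$K(i)$. Being diagonalisable over~$K$, they are scalars. Thus our torus is maximal $K$-split. The condition $c_1=c_2$ forces $b$ to be even, and the least value of \eqref{eq:wt} becomes~$22$.
\end{proof}

\section{Evaluating $p$-adic integrals via an equivariant resolution}\label{sec:res}

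We return to an arbitrary~$L$ and put $\kappa=\dim\aG$. The group $\aG$ is the open subset of $\aM$ on which $\det\ne0$. Let $\aGm$ act on $\aM$ by $x\mapsto x\delta(t)$. Since $x\eps=\eps$ on $\aM$, the map $x\mapsto x-\eps$ embeds $\aM$ equivariantly in the vector space $\{y\in\Mat_h\mid y\eps=0\}$. All weights of $\aGm$ on this space are positive.

We apply functorial resolution and principalisation \cite[Theorems~3.35 and~3.36]{Ko}, which are compatible with group actions. They provide a smooth variety $Y$ and a projective $\aGm$-equivariant morphism $\pi\colon Y\to\aM$ over~$\Q$ with the following properties: $\pi$ is an isomorphism over~$\aG$, and $Y\smallsetminus\aG$ is a simple normal crossings divisor. Let $D_i$, $i\in J$, be its $\Q$-irreducible components. Let $\omega\neq0$ be a right-invariant form of top degree on~$\aG$, and define $A_i\in\Z$ and $B_i\in\N$ by
\[
\operatorname{div}(\pi^*\omega)=-\sum(A_i+1)D_i,\qquad\operatorname{div}(\det\circ\,\pi)=\sum B_iD_i.
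\]
Each $D_I$ is $\aGm$-stable, and is either empty or smooth of pure dimension $\kappa-|I|$. Put
\[
C_I=D_I\cap\pi^{-1}(\eps),\qquad D_I^\circ=D_I\smallsetminus\bigcup\nolimits_{j\notin I}D_j.
\]

Choose also a Levi decomposition $\aG=\aN\rtimes\aH$ over $\Q$ such that $\aH$ contains the image of~$\delta$. After inverting finitely many primes, all these objects have integral models with the same properties. In particular, the two divisors above have no vertical components, $\aN$ is smooth, connected and unipotent, and $\aH$ is reductive. We call a remaining prime $p$ \emph{good} if, in addition, the second assertion of Lemma~\ref{lem:orbit} holds and $\Gamma$ and $L$ have the same local factor at~$p$. Almost all primes are good. For the rest of this section we fix a good prime.

For a variety $E$ over $\F_p$ there is a unique expression $|E(\F_{p^f})|=\sum_jm_j\theta_j^f$, valid for all $f\geq1$, with non-zero integers $m_j$ and distinct non-zero algebraic numbers~$\theta_j$. We use the right-hand side to define $|E|_f$ for all $f\in\Z$. If $E$ is smooth and projective of pure dimension, then Poincar\'e duality gives
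\begin{equation}\label{eq:PD}
|E|_{-f}=p^{-f\dim E}|E|_f,
\end{equation}
and the $\theta_j$ are algebraic integers dividing a power of~$p$. With $q=p^f$ and $X_i=q^{A_i}T^{B_i}$, put
\begin{equation}\label{eq:Zf}
\cZ_f(T)=\sum_{I\subseteq J}\frac{|D_I|_f}{|\aG|_f}\prod_{i\in I}\frac{qX_i-1}{1-X_i},\qquad
\cZ^\circ_f(T)=\sum_{I\subseteq J}\frac{|C_I|_f}{|\aG|_f}\prod_{i\in I}\frac{qX_i-1}{1-X_i}.
\end{equation}

\begin{proposition}\label{pro:denef}
Let $f\ge1$, and let $\fo$ be a complete discrete valuation ring of any characteristic, with maximal ideal~$\fp$, residue field $\F_q$ and fraction field~$\mathcal K$. Put $G^+=\aG(\mathcal K)\cap\Mat_h(\fo)$. Then $\cZ_f(T)$ counts the lattices $\fo^hg$, $g\in G^+$, by their colength in~$\fo^h$. Likewise $\cZ_f^\circ(T)$ counts those with $g\equiv\eps\pmod\fp$.
\end{proposition}

\begin{proof}
The lattices correspond to the cosets $\aG(\fo)g\subseteq G^+$. The congruence $g\equiv\eps$ depends only on the coset, because $\aG\eps=\{\eps\}$. Each coset has volume $q^{-\kappa}|\aG|_f$ for the measure~$|\omega|$. So the first generating function, at $T=q^{-s}$, is
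\[
\frac{q^\kappa}{|\aG|_f}\int_{G^+}|\det g|^s\,|\omega|.
\]
Since $\pi$ is proper, it identifies $G^+$ with $Y(\fo)$ up to a null set.

Let $y\in D_I^\circ(\F_q)$. \'Etale coordinates that include local equations $y_i$ for the $D_i$, $i\in I$, identify the points of $Y(\fo)$ above $y$ with $\fp\times\dots\times\fp$. In these coordinates the integrand is $\prod_{i\in I}|y_i|^{B_is-A_i-1}$. The integral over this set is $q^{-\kappa}\prod_{i\in I}(q-1)X_i/(1-X_i)$. Hence the generating function is
\begin{equation}\label{eq:open}
\sum_{I\subseteq J}\frac{|D_I^\circ|_f}{|\aG|_f}\prod_{i\in I}\frac{(q-1)X_i}{1-X_i}.
\end{equation}
Substituting $\frac{(q-1)X}{1-X}=1+\frac{qX-1}{1-X}$ and expanding gives $\cZ_f(T)$. The condition $g\equiv\eps$ restricts $y$ to $\pi^{-1}(\eps)$, which gives $\cZ^\circ_f(T)$.
\end{proof}

The group $\aH$ is quasi-split over $\Z_p$ and splits over an unramified extension; see \cite[\S3.9]{Ti}. We may thus choose, over $\Z_p$, a Borel subgroup $\aB=\aU\rtimes\aT$ of $\aG$ whose maximal torus $\aT$ contains the image of~$\delta$. Here $\dim\aU=\nu$. Frobenius acts on the cocharacter lattice of $\aT$ as an automorphism $\phi$ of finite order. Its fixed lattice $\Xi$ is the cocharacter lattice of the maximal split subtorus $\aS$ of~$\aT$. The torus $\aS$ is maximal $\Q_p$-split in~$\aG$, so $\Xi$ has rank~$\rho_p$.

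\begin{lemma}\label{lem:order}
For $f=\pm1$ and $q=p^f$ we have $|\aG|_{-f}=(-1)^{\rho_p}q^{-\kappa-\nu}|\aG|_f$.
\end{lemma}

\begin{proof}
By Lang's theorem, $|\aG|_f=|\aG/\aB|_f\,\det(q-\phi^f)\,q^\nu$ for all $f\geq 1$, and hence for all $f\in\Z$. Apply \eqref{eq:PD} to $\aG/\aB$, and use $q^{-1}-\phi^{-f}=-q^{-1}\phi^{-f}(q-\phi^f)$. This gives the claim with the sign $\det(-\phi)$. The non-real eigenvalues of $\phi$ come in inverse pairs, and $1$ has multiplicity~$\rho_p$. So the sign is $(-1)^{\rho_p}$.
\end{proof}

In particular $|\aG|_{-1}\ne0$, so that \eqref{eq:Zf} makes sense for $f=-1$.

\begin{definition}\label{def:inv}
Following \cite{DM,Vo}, we put $\zeta^\wedge_{\Gamma,p}(s)|_{p\to p^{-1}}=\cZ_{-1}(p^{s})$.
\end{definition}

\begin{remark}
This does not depend on our choices. For $f\geq1$, the coefficients of $\cZ_f(T)$ count isomorphic Lie sublattices over the unramified extension of degree~$f$, and a quotient of exponential sums in $f$ is determined by its values for $f\geq1$. If $\zeta^\wedge_{\Gamma,p}(s)=F(p,p^{-s})$ for almost all~$p$, then Rossmann's stability theorem~\cite{Ro} gives $\cZ_f(T)=F(p^f,T)$ for almost all $p$ and all~$f$. In that case the operation yields $F(p^{-1},p^s)$, as in~\cite{BKO}.
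\end{remark}

\begin{lemma}\label{lem:core}
For all $f\in\Z$ and $q=p^f$ we have $|D_I|_{-f}=q^{|I|-\kappa}|C_I|_f$.
\end{lemma}

\begin{proof}
We work over $\F_p$. Recall that $\pi$ is proper and that $\aGm$ contracts $\aM$ to $\eps$ with positive weights. Hence every point of $D_I$ has a limit as $t\to0$, and it has a limit as $t\to\infty$ if and only if it lies in~$C_I$. The fixed locus of $D_I$ is smooth and closed in~$C_I$, so its connected components $E$ are smooth and projective.

Let $n^+(E)$ and $n^-(E)$ be the numbers of positive and negative weights on the tangent spaces of $D_I$ along~$E$. Then $\dim E+n^+(E)+n^-(E)=\kappa-|I|$. By the theorem of Bia{\l}ynicki-Birula \cite{BB,He}, the points that tend to a given $y\in E$ as $t\to0$ form an affine space of dimension $n^+(E)$ over the residue field of~$y$. The same holds for $t\to\infty$ and $n^-(E)$. Therefore
\begin{equation}\label{eq:BB}
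|D_I|_f=\sum_Eq^{n^+(E)}|E|_f,\qquad|C_I|_f=\sum_Eq^{n^-(E)}|E|_f
\end{equation}
for $f\ge1$, and hence for all~$f$. Now apply \eqref{eq:PD} to each~$E$.
\end{proof}

\begin{proposition}\label{pro:rec}
For $f=\pm1$ we have $\cZ_{-f}(T^{-1})=(-1)^{\rho_p}p^{f\nu}\cZ^\circ_f(T)$.
\end{proposition}

\begin{proof}
Inverting $q$ and $X$ multiplies $(qX-1)/(1-X)$ by~$q^{-1}$. Together with Lemma~\ref{lem:core}, this gives $|\aG|_{-f}\,\cZ_{-f}(T^{-1})=q^{-\kappa}|\aG|_f\,\cZ_f^\circ(T)$. The claim follows from Lemma~\ref{lem:order}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:orbit} and Proposition~\ref{pro:denef}, with $\fo=\Z_p$, give $\zeta^\wedge_{\Gamma,p}(s)=\cZ_1(p^{-s})$. This is~\eqref{eq:main}. If $\delta$ is positive, then $g\equiv\eps$ means $L_pg\subseteq pL_p$. So \eqref{eq:rec} is the case $f=1$ of Proposition~\ref{pro:rec}.
\end{proof}

\section{Computation of the local zeta functions for two families}

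In both families $L=V\oplus Z$, where $Z$ is central and spans the derived algebra. All maps $1+\chi$ with $\chi\in\Hom(V,Z)\otimes\Q_p$ are automorphisms. Suppose that a sublattice isomorphic to $L_p$ has image $V'$ in $V_p$ and meets $Z_p$ in~$Z'$. Then every sublattice with these two invariants is isomorphic to~$L_p$, and there are
\begin{equation}\label{eq:lifts}
|Z_p:Z'|^{\operatorname{rank}V}
\end{equation}
of them. In class $2$ the group and the Lie lattice have the same local factors at all primes; see \cite[Remark~2.2]{BKO} and \cite[\S2.1]{BGS}.

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
We write $R_j$ for $\Z_p\otimes R_j$. By Lemma~\ref{lem:autflag}, the image of $L_p$ under an automorphism of $L_{\Q_p}$ has the three successive quotients
\begin{equation}\label{eq:three}
p^\lambda\Lambda^{m-1},\qquad(p^\lambda\Lambda^m)^\vee,\qquad\Lambda^\vee.
\end{equation}
Here $\lambda\in\Z$, and $\Lambda=R_1\beta$ for a graded automorphism $\beta$ of $\Q_p\otimes R$. Powers of $\Lambda$ are taken in this ring.

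By Demazure~\cite{Dem}, the automorphism group of the flag variety is the adjoint group of type~$\Phi$, extended by the diagram automorphisms that preserve~$\Omega$. The latter are defined over~$\Z$. By the Cartan decomposition, an automorphism of $\Z_p\otimes R$ moves $\Lambda$ to a unique lattice
\[
\bigoplus_{\tau\in\Omega}p^{-a(\tau)}\Z_px_\tau,\qquad a(\tau)=c+\sum_{i=1}^le_i\hgt_i(\tau),\qquad c\in\Z,\ e_i\in\N_0.
\]
By Macdonald's formula for the size of a double coset~\cite{Ma}, the number of $\Lambda$ with given invariants $c,e_1,\dots,e_l$ is
\begin{equation}\label{eq:mac}
p^{\sum k_ie_i}\sum_{w\in W,\ \Des(w)\subseteq\{i\,\mid\, e_i>0\}}p^{-\ell(w)}.
\end{equation}
From now on we may assume that $\Lambda$ is the diagonal lattice above.

Put $D=\sum d_ie_i$. The first two lattices in \eqref{eq:three} are integral if and only if
\[
e_0:=\lambda-(m-1)(c+D)\ge0\qquad\text{and}\qquad e_\infty:=mc-\lambda\ge0.
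\]
Solving gives $c=(m-1)D+e_0+e_\infty$ and $\lambda=m(m-1)D+me_0+(m-1)e_\infty$. In particular $c\ge0$, so the third lattice is then integral too. Thus $e_0,e_1,\dots,e_l,e_\infty$ range freely over~$\N_0$.

The mean of $a$ over $\Omega$ is $\bar a=e_0+e_\infty+\sum_{i=1}^lt_ie_i$. The weights of $R_j$ sum to zero, so the mean of $a(\tau_1)+\dots+a(\tau_j)$ over all chains is~$j\bar a$. Hence the index of our sublattice is $p$ to the power
\begin{equation}\label{eq:index}
r_{m-1}\big(\lambda-(m-1)\bar a\big)+r_m(m\bar a-\lambda)+n\bar a=B_0e_0+B_\infty e_\infty+\sum_{i=1}^lB_ie_i.
\end{equation}

Next we count the possible images $V'$ for given $(\Lambda,\lambda)$. They are obtained by applying the maps in Lemma~\ref{lem:autflag}(2). The functional $\psi$ gives an integral $V'$ exactly when it is integral on $p^\lambda\Lambda^{m-1}R_m$. Two functionals give the same $V'$ exactly when their difference is integral on $p^{2\lambda}\Lambda^{2m-1}$. So the number of images is
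\[
\vartheta=|p^\lambda\Lambda^{2m-1}:\Lambda^{m-1}R_m|.
\]

For a monomial $x$ of degree $2m-1$ in the $x_\tau$, let $a^*(x)$ be the largest sum of the values $a(\tau)$ over $m-1$ of its factors. The elements $p^{-a^*(x)}x$ span $\Lambda^{m-1}R_m$. A straightening step replaces two factors $x_\sigma x_\tau$ by $x_{\sigma'}x_{\tau'}$, where
\[
a(\sigma')+a(\tau')=a(\sigma)+a(\tau),\qquad a(\sigma')\ge\max\{a(\sigma),a(\tau)\}.
\]
Such a step does not decrease~$a^*$. Straightening terminates, since it increases the sum of the squared heights of the factors. Hence the elements $p^{-a^*(x)}x$ with $x$ standard form a basis of $\Lambda^{m-1}R_m$. For standard $x$ we have $a^*(x)=a(\tau_1)+\dots+a(\tau_{m-1})$. Therefore
\[
\log_p\vartheta=\sum_{\tau_1\ge\dots\ge\tau_{2m-1}}\Big(\sum_{j=m}^{2m-1}a(\tau_j)-\lambda\Big)
=r_{2m-1}e_\infty+\sum_{i=1}^le_i\sum_{\tau_1\ge\dots\ge\tau_{2m-1}}\ \sum_{j=m}^{2m-1}\hgt_i(\tau_j).
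\]
Finally, the factor \eqref{eq:lifts} is $p^{A_0\bar a}$. Combining these two factors with \eqref{eq:mac} and \eqref{eq:index}, we obtain
\[
\sum_{w\in W}p^{-\ell(w)}\sum X_0^{e_0}X_\infty^{e_\infty}X_1^{e_1}\cdots X_l^{e_l},
\]
where the inner sum is subject to $e_i\ge1$ for $i\in\Des(w)$. Summing the geometric series gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Let $p$ be large, and in particular odd. By Lemma~\ref{lem:orbit} it suffices to use the automorphisms in Lemma~\ref{lem:autquad}. We may take $\lambda=p^k$ with $k\ge0$. The resulting sublattices have index $p^{k(d+2n)}$, and the factor \eqref{eq:lifts} is $p^{2kdn}$. In each $\Z_p\otimes P_i$ we may choose any sublattice of index~$p^{2k}$, which gives $(p^{2k+1}-1)/(p-1)$ choices.

The matrices \eqref{eq:matrix} with $\lambda=1$ form an abelian group, in which the entries $c$ multiply and the entries $b,b'$ add. Write $c=1+c_1+c_2$, so that $c^{-1}=1-c_1+(c_1^2-c_2)$. Additive measure in the coordinates $c_1,c_2,b,b'$ is a Haar measure on this group, and the integral matrices have volume~$1$. For $\lambda=p^k$, the matrix \eqref{eq:matrix} is integral exactly when $p^kc_1$, $p^kc_2$, $p^kb$, $p^kb'$ and $p^kc_1^2=2p^kQ(c_1)$ are integral. These conditions define a set of volume $p^{3rk}N_k(p)$. This is the number of choices in $\Z_p\otimes\cA^{\oplus2}$, and the formula follows.

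Now take $Q_1=v_0v_3-v_1^2$ and $Q_2=v_2^2-v_1v_3+v_0v_1$, so that $n=15$ and $d=46$. These forms define the elliptic curve $E\colon y^2=x^3-x$, embedded in $\mathbb P^3$ by $(1:x:y:x^2)$. Thus $N_1(p)=1+(p-1)|E(\F_p)|$.

Suppose that the zeta function were finitely uniform. The term $k=1$ then shows that, for large~$p$, the number $a_p=p+1-|E(\F_p)|$ is given by one of finitely many rational functions of~$p$. Since $|a_p|\le2\sqrt p$, those that occur infinitely often are bounded, and so $a_p$ is bounded. But every prime $p\equiv1\pmod4$ has the form $(a_p/2)^2+b^2$ with $b\in\Z$. There would then be only $O(\sqrt N)$ such primes below~$N$, a contradiction.
\end{proof}

\section{Local functional equations, degrees and meromorphic continuation}

In this section we deduce Theorems~\ref{thm:feq} and~\ref{thm:deg} and Corollaries~\ref{cor:mero} and~\ref{cor:class3}.

\begin{proof}[Proof of Theorem~\ref{thm:feq}]
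Take $\delta$ to be the natural grading. For almost all~$p$, the Lie lattice $L_p$ is generated by its elements of degree~$1$. So $g\in\aG(\Q_p)$ maps $L_p$ into $pL_p$ if and only if it maps these elements into~$pL_p$. This happens if and only if $\delta(p)^{-1}g\in G^+$. Hence the sum in \eqref{eq:rec} is the integral of $|\det|_p^s$ over $\delta(p)G^+$, for the normalised right Haar measure.

We have $\det\delta(p)=p^b$. Conjugation $x\mapsto\delta(p)x\delta(p)^{-1}$ acts on $\Der_j$ as~$p^{-j}$. Thus left translation by $\delta(p)$ multiplies the right Haar measure by $p^{\sum j\dim\Der_j}$. The sum in \eqref{eq:rec} is therefore $p^{\sum j\dim\Der_j-bs}\zeta^\wedge_{\Gamma,p}(s)$, as required.

In class $2$ we have $b=d+2n$. Only $\Der_0$ and $\Der_1$ are non-zero, and $\Der_1=\Hom(L_{(1)},L_{(2)})$ has dimension~$dn$.
\end{proof}

For the proof of Theorem~\ref{thm:deg} we need the lowest term of $\cZ^\circ_{\pm1}$. Put
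\[
M_p=\frac{p-1}{\gcd(p-1,\wt(L_\Q)!)}.
\]
Note that $M_p\to\infty$ and $p\equiv1\pmod{M_p}$.

\begin{proposition}\label{pro:lead}
Let $p$ be good and $f=\pm1$. Then
\[
\cZ^\circ_f(T)=\gamma_f\,T^{\wt(L_{\Q_p})}+\text{higher terms},\qquad\text{where}\quad\gamma_f\in c(L_{\Q_p})+M_p\,\Z[1/p].
\]
\end{proposition}

\begin{proof}
Write $w=\wt(L_{\Q_p})$ and $c=c(L_{\Q_p})$.

\emph{Step 1.} We prove the assertion for every $f\ge1$ coprime to the order of~$\phi$, with $\gamma_f\in c+M_p\Z$. For such $f$ the fixed lattice of $\phi^f$ is~$\Xi$. We apply Proposition~\ref{pro:denef} with $\fo=\F_q[[t]]$. The Iwasawa decomposition for $\aH$ \cite[\S3.3]{Ti}, together with $\aN\subseteq\aU$, gives
\[
\aG(\mathcal K)=\coprod_{\xi\in\Xi}\aG(\fo)\,\aU(\mathcal K)\,\xi(t).
\]
The union is disjoint because $\aG(\fo)\cap\aB(\mathcal K)=\aB(\fo)$.

Choose a basis of $\F_p\otimes L$ in which $\aS$ is diagonal and $\aU$ is upper unitriangular. Let $\mathcal L_\xi$ be the set of lattices $\fo^hg$, where $g=u\xi(t)$ with $u\in\aU(\mathcal K)$, and $g$ is integral with $g\equiv\eps\pmod t$. The diagonal of $g$ is that of~$\xi(t)$. So $\mathcal L_\xi$ is empty unless $\xi$ is a grading with $\xi(0)=\eps$. In that case $\mathcal L_\xi$ contains $\fo^h\xi(t)$, and the colength of each of its members is the weight of~$\xi$. By Lemma~\ref{lem:tight}, it remains to show that $|\mathcal L_\xi|\equiv1\pmod{M_p}$ when this weight is~$w$.

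Let $a\in\F_p^\times$ act on lattices by the substitution $t\mapsto at$, followed by right multiplication by $\xi(a)^{-1}$. This sends $u(t)\xi(t)$ to $u(at)\xi(t)$. As $\eps\xi(a)^{-1}=\eps$, it preserves~$\mathcal L_\xi$.

Write $\xi(t)=\mathrm{diag}(t^{\xi_1},\dots,t^{\xi_h})$. Each member of $\mathcal L_\xi$ is spanned by the rows of a unique upper triangular matrix that has this diagonal and whose other entries in column $j$ are polynomials of degree less than~$\xi_j$. The element $a$ multiplies the coefficient of $t^i$ in such an entry by $a^{i-\xi_j}$, and $1\le\xi_j-i\le\wt(L_\Q)$. So every lattice other than $\fo^h\xi(t)$ has a stabiliser of order at most $\wt(L_\Q)$, and the length of its orbit is divisible by~$M_p$. This completes Step~1, which includes the case $f=1$.

\emph{Step 2.} We pass to $f=-1$. Let $E_k(f)$ be the coefficient of $T^k$ in $|\aG|_f\,\cZ_f^\circ(T)$. By \eqref{eq:BB} and the proof of Lemma~\ref{lem:order}, both $E_k(f)$ and $|\aG|_f$ are integral linear combinations of functions~$\theta^f$. Here each $\theta$ is a unit of the ring $\mathcal R$ obtained from the integers of a suitable number field by inverting~$p$.

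Let $\mathfrak a$ be a non-zero ideal of~$\mathcal R$. Since $\mathcal R/\mathfrak a$ is finite, both functions are periodic modulo~$\mathfrak a$. Hence there is an $f\ge1$, congruent to $-1$ modulo the order of $\phi$, with
\[
E_k(f)\equiv E_k(-1)\quad\text{and}\quad|\aG|_f\equiv|\aG|_{-1}\pmod{\mathfrak a}.
\]
For $k<w$, Step~1 shows that $E_k(-1)$ lies in every non-zero ideal, so it vanishes. For $k=w$ take $\mathfrak a=M_p|\aG|_{-1}\mathcal R$. Then $E_w(-1)\equiv\gamma_f|\aG|_f\equiv c\,|\aG|_{-1}$ modulo~$\mathfrak a$, so $\gamma_{-1}\in c+M_p\mathcal R$. Finally, $\gamma_{-1}$ is rational by Proposition~\ref{pro:rec}, and $\mathcal R\cap\Q=\Z[1/p]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
By \eqref{eq:cbound} we have $M_p>c(L_{\Q_p})+1$ for almost all~$p$, and then $\gamma_{\pm1}\ne0$. Proposition~\ref{pro:rec} gives
\begin{equation}\label{eq:infty}
\cZ_1(T^{-1})=(-1)^{\rho_p}p^{-\nu}\gamma_{-1}T^{\wt(L_{\Q_p})}+\text{higher terms}.
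\end{equation}
So $\cZ_1(T)$ has degree $-\wt(L_{\Q_p})$.

Suppose that a functional equation holds at such a prime. By Proposition~\ref{pro:rec}, it reads $\cZ_1^\circ(T)=\pm p^{a(p)-\nu}T^{b(p)}\cZ_1(T)$. Comparing lowest terms gives $\gamma_1=\pm p^{a(p)-\nu}$, whence $c(L_{\Q_p})\equiv\pm1\pmod{M_p}$. Therefore
\begin{equation}\label{eq:unique}
b(p)=\wt(L_{\Q_p})\qquad\text{and}\qquad c(L_{\Q_p})=1.
\end{equation}

Now suppose that this holds for almost all~$p$. Fix a maximal torus of $\aAut(L)$ defined over~$\Q$, and apply \eqref{eq:unique} at a large prime where it splits. We find that the torus contains, over~$\overline\Q$, exactly one tight grading of least weight. This grading is Galois invariant, so it is defined over~$\Q$. Every grading over any field $K$ is conjugate into the torus over~$\overline K$. Hence $\wt(L_K)=\wt(L_\Q)$ for all~$K$, and $b(p)=\wt(L_\Q)$.
\end{proof}

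\begin{remark}
In the finitely uniform case, \cite{BKO2} uses functional equations of the form $F(X^{-1},T^{-1})=\pm X^aT^bF(X,T)$, where $F(p,T)=\cZ_1(T)$ for infinitely many~$p$. Such an equation gives $\cZ_1(T^{-1})=\pm p^{-a}T^b+\cdots$ for almost all of these primes. Comparison with \eqref{eq:infty} again yields~\eqref{eq:unique}. So Theorem~\ref{thm:deg} and Corollary~\ref{cor:class3} also hold with this meaning of a functional equation.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:class3}]
Take groups with rational Lie algebras $L'_\Q$ and~$L''_\Q$. Part (1) follows from Lemma~\ref{lem:small} and~\eqref{eq:unique}. Part (2) follows from Lemma~\ref{lem:small} and Theorem~\ref{thm:deg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mero}]
A proper pro-isomorphic subgroup gives, for some~$p$, an automorphism of $L_{\Q_p}$ whose eigenvalues are integral and not all units. Their valuations define a non-trivial grading. Hence $\eps\ne1$, so $\eps\notin\aG$ and $J\ne\varnothing$. Define $\alpha$ as in the statement, and put $\eta=1/(4\max B_i)$. For $\mathrm{Re}(s)>\alpha-\eta$ we have $|X_i|\le p^{-3/4}$ for all~$i$.

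Every local factor converges on this half-plane. For good primes this is clear from~\eqref{eq:open}. For an arbitrary prime, the subgroups counted are the images of the pro-$p$ completion of $\Gamma$ under automorphisms of $L_{\Q_p}$ that lie in a bounded subset of $\Mat_h(\Q_p)$. The stabiliser of that completion is compact and open. By the compactness argument in Lemma~\ref{lem:orbit}, the subgroups lie in finitely many $\aG(\Q_p)$-orbits. So for real~$s$ the local factor is bounded by a finite sum of multiples of integrals $\int|\det|_p^s|\omega|$ over bounded subsets of $\aM(\Q_p)$. The preimages of these subsets in $Y(\Q_p)$ are relatively compact. There the integrand is locally a constant times $\prod|y_i|_p^{B_is-A_i-1}$, which is integrable when $s>\max A_i/B_i$. Note that $\max A_i/B_i<\alpha-\eta$.

Let $K_i$ be the algebraic closure of $\Q$ in the function field of~$D_i$, and let $l_i(p)$ be the number of primes of $K_i$ of degree $1$ above~$p$. The Lang--Weil estimates give
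\[
|D^\circ_{\{i\}}|_1=\big(l_i(p)+O(p^{-1/2})\big)p^{\kappa-1},\qquad|D_I^\circ|_1=O(p^{\kappa-|I|}),\qquad|\aG|_1=\big(1+O(p^{-1/2})\big)p^\kappa.
\]
By \eqref{eq:open} we obtain, uniformly on the half-plane,
\[
\zeta^\wedge_{\Gamma,p}(s)=1+\sum_{i\in J}l_i(p)X_i+O(p^{-5/4}).
\]
The Euler factor at $p$ of the product of Dedekind zeta functions $\prod_i\zeta_{K_i}(B_is-A_i)$ has the same expansion. Consequently
\[
\zeta^\wedge_\Gamma(s)=\Psi(s)\prod_{i\in J}\zeta_{K_i}(B_is-A_i),
\]
where $\Psi$ is an Euler product that converges absolutely and is holomorphic for $\mathrm{Re}(s)>\alpha-\eta$, and $\Psi(\alpha)>0$. This gives the abscissa and the continuation.

The only pole on the line $\mathrm{Re}(s)=\alpha$ is at $s=\alpha$, and it has order~$\beta$. Moreover $\alpha>0$, because for almost all $p$ the sublattice $L_p\delta(p)$ contributes a subgroup whose index is a fixed power of~$p$. The asymptotic formula now follows from the Tauberian theorem \cite[Theorem~4.20]{dSG}.
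\end{proof}

\end{document}
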